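\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumptions}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\numberwithin{equation}{section}

\begin{document}
\title{The Langevin Limit of a Heavy Particle\\ in a Chaotic Hamiltonian Bath}
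\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Langevin equation, with friction as well as noise, from a closed Hamiltonian system. A particle of mass $\eps^{-2}$ interacts, through forces of order one, with about $\eps^{-1}$ confined molecules whose motion is Anosov and exponentially mixing. The coupling acts in both directions, and only the initial state of the molecules is random. We prove that the position and velocity of the particle converge to a Langevin diffusion, with the Green--Kubo noise and the friction predicted by Berry and Robbins. For two classes of gases on negatively curved manifolds we verify all the hypotheses and obtain Einstein's relation. The main step is an integration by parts formula for the coupled flow whose constants depend neither on time nor on the number of molecules.
\end{abstract}

\section{Introduction}

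A heavy body in a bath of light ones is expected to feel two forces, a white noise and a friction. Melbourne and Stuart~\cite{MS} showed how a fast chaotic flow produces the noise. Friction is the reaction of the bath to the motion of the body, so it lies outside their skew product setting. They pointed to MacKay's programme~\cite{MacKay}, which asks for a derivation of both forces from Hamiltonian mechanics with chaotic fast variables. Here we give such a derivation for a bath of many chaotic molecules.

Let $Z$ be a symplectic manifold, the phase space of one molecule, and consider
\[
H=\tfrac12\eps^2|P|^2+U(Q)+\sum_{i=1}^N h(Q,z_i),\qquad Q,P\in\R^d,\quad z_i\in Z,
\]
with $N$ of order $\eps^{-1}$. Put $V=\eps P$ and $F=-\nabla_Qh$, and let $X(Q,\cdot)$ be the Hamiltonian vector field of $h(Q,\cdot)$. Hamilton's equations are
\begin{subequations}\label{eq:ode}
\begin{align}
\dot Q&=\eps V,\qquad \dot V=-\eps\nabla U(Q)+\eps\sum_{i=1}^NF(Q,z_i),\\
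\dot z_i&=X(Q,z_i),\qquad i=1,\dots,N.
\end{align}
\end{subequations}
We write $x=(Q,V)$ and $x^{(\eps)}(\tau)=x(\tau/\eps)$.

The \emph{frozen flow} $\phi_t$ moves $(Q,z)$ along $X$ with $Q$ held fixed. It preserves each energy shell $\Lambda_{Q,e}=\{z:h(Q,z)=e\}$ and the Liouville measure $\delta(h-e)\,dz$ on it. Let $\varrho(Q,e)$ be the mass of this measure, $\mu_{Q,e}$ its normalization, and $\av{A}(Q,e)=\int A\,d\mu_{Q,e}$. Given a finite measure $\nu$ describing the energies of the molecules, define
\begin{equation}\label{eq:coeff}
\begin{gathered}
K_{ab}(Q,e)=\int_0^\infty\av{(F_a\circ\phi_t)\,F_b}\,dt,\\
\Sigma(Q)=\int(K+K^T)\,d\nu(e),\qquad
\Gamma(Q)=\int\frac1\varrho\,\frac{\partial(\varrho K)}{\partial e}\,d\nu(e).
\end{gathered}
\end{equation}
The limit will be the Langevin equation
\begin{equation}\label{eq:sde}
dQ=V\,d\tau,\qquad dV=-\nabla U(Q)\,d\tau-\Gamma(Q)V\,d\tau+\sqrt{\Sigma(Q)}\,dW,
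\end{equation}
driven by a standard Brownian motion $W$ in $\R^d$.

\begin{thm}\label{thm:main}
Under Assumptions~\ref{ass} below, $K$, $\Sigma$ and $\Gamma$ are smooth. Suppose that the solution of~\eqref{eq:sde} started at $(Q_0,V_0)$ does not explode, and let $T>0$. Then $x^{(\eps)}$ is defined on $[0,T]$ with probability tending to one, and it converges to that solution in law in $C([0,T],\R^{2d})$ as $\eps\to0$.
\end{thm}

\begin{assumptions}\label{ass}
The functions $U$ and $h$ are $C^\infty$, and there is an open interval $I$ with the following properties.
\begin{enumerate}
\item The map $(Q,z)\mapsto(Q,h(Q,z))$ is a proper submersion of $\cM=h^{-1}(I)$ onto $\R^d\times I$. The frozen flow is Anosov on each shell $\Lambda_{Q,e}$ with $e\in I$.
\item For $(Q,e)$ in any compact subset of $\R^d\times I$, there are uniform constants $C,\gamma_0>0$ such that
\[
|\av{(A\circ\phi_t)B}-\av A\av B|\le Ce^{-\gamma_0t}\|A\|_{C^1}\|B\|_{C^1}
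\]
for all $t\ge0$ and $A,B\in C^1(\Lambda_{Q,e})$.
\item The mean force vanishes: $\av F=0$ on $\R^d\times I$.
\item The point $x(0)=(Q_0,V_0)$ is fixed. The $z_i(0)$ are independent with laws $\mu_{Q_0,e_i}$. The energies $e_i$, which may depend on $\eps$, lie in a fixed compact interval $I_0\subset I$, and $\eps\sum_{i=1}^N\delta_{e_i}\to\nu$ weakly.
\end{enumerate}
\end{assumptions}

\begin{remark}\label{rem}
(a) Let $S$ be a closed connected manifold of dimension $n\ge2$ and negative curvature, and let $\alpha_1,\dots,\alpha_d$ be closed one-forms on $S$. Take $Z=T^*S$, $I=(0,\infty)$ and
\[
h(Q,q,p)=\tfrac12\Bigl|p-\sum_bQ_b\alpha_b\Bigr|^2 .
\]
Translation by a closed form is symplectic, so every frozen flow is the geodesic flow at speed $\sqrt{2e}$. This gives assumption~1. Assumption~2 is Liverani's theorem that contact Anosov flows mix exponentially~\cite{Liv}, applied to a single flow. The force $F_b=\alpha_b(\dot q)$ is odd in the velocity, which gives assumption~3. Here $K=e^{1/2}K_1$ with $K_1$ constant. An observable of zero variance has zero integral over every closed orbit~\cite{Rat73}, so $K_1$ is positive definite when the cohomology classes of the $\alpha_b$ are independent.

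For $d=1$ and quadratic $U$ this is an oscillating circuit, with $Q$ the magnetic flux through a conductor and $F$ the current carried by one electron (compare~\cite{RB}). Theorem~\ref{thm:main} then yields Ohm's law and Johnson--Nyquist noise, with no thermostat.

\smallskip\noindent
(b) Let $g_Q$ be a smooth family of metrics of curvature $-1$ on a closed connected oriented surface, and let $h=\frac12|p|^2_{g_Q}$. The mixing constants are controlled by a lower bound on the first eigenvalue of the Laplacian~\cite{Rat87,Mat}, so assumption~2 holds. Assumption~3 holds because the area does not depend on $Q$. Now $K=e^{3/2}K_1(Q)$, and the friction may vary with position.

\smallskip\noindent
(c) In both examples $\varrho$ is proportional to $e^{n/2-1}$ and $K=e^{p}K_1(Q)$, with $p=\frac12$ or $\frac32$. Time reversal shows that $K_1$ is symmetric. Hence~\eqref{eq:coeff} gives Einstein's relation
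\[
\Sigma(Q)=2\Theta\,\Gamma(Q),\qquad
\Theta=\frac{\int e^p\,d\nu}{(p+\frac n2-1)\int e^{p-1}\,d\nu}\qquad(\nu\ne0),
\]
and~\eqref{eq:sde} preserves the Gibbs density $\exp\{-(\frac12|V|^2+U)/\Theta\}$. If $\nu$ is a truncated Maxwell distribution, then $\Theta$ tends to its temperature as the truncation is removed.
\end{remark}

Rigorous derivations of the Langevin equation have mostly used two kinds of bath. One consists of harmonic oscillators, which can be integrated explicitly~\cite{FKM,KSTT}. The other is a gas in which repeated encounters with the same molecule are negligible~\cite{Hol,DGL,KuL,BGS}. Our scaling, with the number of molecules proportional to the square root of the mass ratio, is that of~\cite{Hol,DGL}. However, our molecules never leave. Each one acts on the particle for about $\eps^{-1}$ of its own correlation times, and memory is lost only through chaos.

For chaotic baths the expected answer has long been known. The link between friction and force correlations goes back to Kirkwood~\cite{Kir}. The formula for $\Gamma$ comes from the formal arguments of Wilkinson~\cite{Wil} and of Berry and Robbins~\cite{BR}, who call its antisymmetric part geometric magnetism. The accompanying noise is discussed in~\cite{Jar,MacKay}. On the rigorous side, the theory for skew products is now very general~\cite{KM,CFKMZ}. Feedback on a fast system of fixed dimension is treated in~\cite{Dol,DSL}, and with added noise in~\cite{EGK}. The closest Hamiltonian results are those of Dolgopyat and Liverani~\cite{DL}, on the exchange of energy between a fixed number of weakly coupled geodesic flows, and of Chernov and Dolgopyat~\cite{CD}, on a heavy disk struck by one light particle in a dispersing billiard. The limit process for the disk has no friction term, and a growing number of light particles is among the open problems in~\cite{CD}. As far as we know, Theorem~\ref{thm:main} is the first derivation of~\eqref{eq:sde} from a confined chaotic bath with interactions of order one.

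The difficulty is that feedback and high dimension occur together. A change in one molecule alters the path of the particle, and can thereby change the orbit of every other molecule completely within a time of order $\log\eps^{-1}$. So the molecules cannot be compared pathwise with independent ones. Nor do the results in fixed dimension control their constants as $N\to\infty$. Our substitute for independence is Proposition~\ref{prop:D}. It provides a variation of the initial data which, at a prescribed time, moves one molecule in an unstable direction and barely moves the rest. Its divergence is bounded uniformly in time and in $N$.

Several ingredients are borrowed. Integrating by parts in this way is in the spirit of Malliavin calculus and of Ruelle's unstable divergence~\cite{Rue}, and the variation is built by the Lyapunov--Perron method. Estimates that treat one site at a time are familiar from coupled map lattices~\cite{KL}. Proposition~\ref{prop:frozen} adapts the cone estimates of~\cite{BT,FRS}. The limit is identified through a martingale problem, as in~\cite{Dol,CD}.

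\section{Diffusion Limit}

We first estimate the frozen flow, then transfer the estimate to the coupled flow, and finally compute the generator of the slow motion. Throughout, $\eps$ is small, and $N\le C\eps^{-1}$ by assumption~4. Constants $C,c>0$ may change from line to line. They do not depend on $\eps$, on $N$, on the labels of the molecules or on time. Repeated indices $a,b\in\{1,\dots,d\}$ are summed.

\subsection*{Preliminaries}

Choose compact intervals $I_0\subset I_1\subset I_2\subset I$, each in the interior of the next. Let $\beta$ be a smooth function equal to $0$ on $I_1$ and to $1$ near the endpoints of $I_2$. Fix $r_0>|x(0)|$ and a smooth $\theta:\R^{2d}\to\R^d$ with $\theta(x)=V$ for $|x|\le r_0$ and $\theta(x)=0$ for $|x|\ge2r_0$. Embed $Z$ in some $\R^\ell$, and define vector fields on $\cM$ by
\[
Y_b=\partial_{Q_b}+\beta(h)F_b\,\frac{\nabla_zh}{|\nabla_zh|^2},\qquad\text{so that}\quad Y_bh=-(1-\beta(h))F_b .
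\]
Write $w_i=(Q,z_i)$ and $e_i(t)=h(w_i(t))$. Until the last paragraph of this section we replace~\eqref{eq:ode} by
\begin{equation}\label{eq:cut}
\dot V=-\eps\nabla U(Q)+\eps\sum_iF(w_i),\qquad \dot w_i=X(w_i)+\eps\,\theta_b(x)Y_b(w_i).
\end{equation}
In particular $\dot Q=\eps\theta(x)$. The two systems agree while $|x|\le r_0$ and all $e_i(t)\in I_1$. Under~\eqref{eq:cut} every $w_i$ stays in the compact set $\cK=\{|Q|\le2r_0,\ h\in I_2\}$. Let $\cK'\subset\cM$ be a compact union of shells containing $\cK$ in its interior. Unless indicated otherwise, $C^q$ norms are taken over $\cK'$.

Extend functions and vector fields to a tubular neighbourhood of $Z$, making them constant along the normal fibres. The extended frozen flow preserves the distance to $Z$. The unstable bundles of the shells form a continuous bundle $E^u$, uniformly expanded over compact unions of shells. Consider the invariant flag
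\[
E^u\subset T\Lambda_{Q,e}\subset T\cM\subset\R^{d+\ell}.
\]
On each successive quotient $d\phi_t$ is bounded for $t\ge0$, so it grows at most quadratically on $\R^{d+\ell}/E^u$. The linear graph transform therefore gives a continuous invariant splitting
\[
\R^{d+\ell}=E^u\oplus E^{cs},\qquad \|d\phi_t|E^{cs}\|\le C(1+t)^2\quad(t\ge0).
\]
Since $E^u\subset\{0\}\times\R^\ell$, the projection onto $E^u$ along $E^{cs}$ restricts to a projection $\pi^0(w)$ of $\R^\ell$.

Around each point of $\cK$ choose coordinates $\chi=(\chi^u,\chi^c)$ on $\cM$ such that $Q$ and $h$ are among the components of $\chi^c$. We arrange that, at the centre of the chart, $\ker d\chi^c=E^u$, $\ker d\chi^u=E^{cs}\cap T\cM$, and the vectors $v_l=\partial/\partial\chi^u_l$ have length at most one. We regard the $v_l$ as constant vectors in $\R^\ell$. Dual variables $\zeta=(\zeta^u,\zeta^c)$ carry the maximum norm. After shrinking the chart, the following hold on its closure for all $\zeta\neq0$:
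\begin{itemize}
\item[(C1)] if $|\zeta^c|\ge|\zeta^u|$, then $\zeta\cdot d\chi$ does not annihilate $E^{cs}\cap T\cM$;
\item[(C2)] if $|\zeta^u_l|=|\zeta|$, then $|\zeta\cdot d\chi(\pi^0v_l)|\ge\frac34|\zeta|$.
\end{itemize}
Fix finitely many such charts, with closures in the interior of $\cK'$, and smooth cutoffs $\psi$ supported in them which sum to $1$ near $\cK$. Let $[B]_s$ be the least number such that, in each chart,
\begin{equation}\label{eq:norm}
|\widehat{\psi B}(\zeta)|\le[B]_s\times
\begin{cases}(1+|\zeta|)^{-s},&|\zeta^c|\ge|\zeta^u|,\\ (1+|\zeta|)^{2},&|\zeta^c|<|\zeta^u|.\end{cases}
\end{equation}
A smooth function $A$ on $\cM$ is \emph{centred} if $\av A=0$. We write $A^\sigma=A\circ\phi_\sigma$.

\subsection*{The frozen flow}

\begin{prop}\label{prop:frozen}
There is $\gamma>0$ with the following property. Let $s\ge0$ be an integer and $\cP$ a differential operator on $\cM$ of order at most one, with smooth coefficients. Then there are $q$ and $C$ such that
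\[
[\cP A^\sigma]_s+\|\av{\cP A^\sigma}\|_{C^s(\cK)}\le Ce^{-\gamma\sigma}\|A\|_{C^q}
\]
for all centred $A$ and all $\sigma\ge0$.
\end{prop}

\begin{proof}
Multiplying by a function of $(Q,h)$, we may suppose that $A$, and hence every $A^\sigma$, is supported in $\cK'$. Integration by parts gives
\[
\widehat{\psi\cP A^\sigma}(\zeta)=\int A^\sigma g_\zeta\,dQ\,dz,
\]
where $g_\zeta$ is $e^{-\mathrm i\zeta\cdot\chi}$ times a smooth amplitude that is affine in $\zeta$. Assumption~2, applied on each shell, yields
\begin{equation}\label{eq:low}
|\widehat{\psi\cP A^\sigma}(\zeta)|\le Ce^{-\gamma_0\sigma}(1+|\zeta|)^2\|A\|_{C^1}.
\end{equation}
We claim that for each $m\ge1$,
\begin{equation}\label{eq:high}
|\widehat{\psi\cP A^\sigma}(\zeta)|\le C_me^{\gamma_0\sigma/2}(1+|\zeta|)^{1-m}\|A\|_{C^m}\qquad\text{if }|\zeta^c|\ge|\zeta^u|.
\end{equation}

To prove this we use the standard pseudodifferential calculus~\cite[\S18.1]{Hor}. All operators are properly supported and act on functions supported in $\cK'$. For $\alpha>0$ let $\cC(\alpha)$ be the cone of covectors $\eta\in T^*\cM$ whose norm on $E^{cs}\cap T\cM$ is at least $\alpha$ times their norm on $E^u$. By (C1) we can fix $\alpha$ so that the covectors $\zeta\cdot d\chi$ in~\eqref{eq:high} lie in $\cC(3\alpha)$. Let $\Psi$ have order zero, principal symbol in $[0,1]$ and wavefront set in $\cC(\alpha)$, and be microlocally the identity on $\cC(2\alpha)$. Let $J$ be elliptic with principal symbol $|\eta|^m$.

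If $\eta\in\cC(\alpha)$ and $t$ is large, then $\eta_t=\eta\circ d\phi_{-t}$ lies in $\cC(3\alpha)$ and $|\eta|\le Ct^2|\eta_t|$. The operator $\mathcal Sf=f\circ\phi_t$ is unitary on $L^2(dQ\,dz)$. By invariance of the calculus under diffeomorphisms, $\mathcal S^{-1}J\Psi\mathcal S$ has wavefront set in $\cC(3\alpha)$. Hence, up to a smoothing operator, it equals $\mathcal RJ\Psi$, where $\mathcal R$ has order zero and principal symbol bounded by $(Ct^2)^m$. The $L^2$ estimate for operators of order zero gives $\|\mathcal Rf\|_{L^2}\le2(Ct^2)^m\|f\|_{L^2}+C_{t,m}\|f\|_{H^{-m}}$. Therefore
\[
\|J\Psi\mathcal Sf\|_{L^2}\le2(Ct^2)^m\|J\Psi f\|_{L^2}+C_{t,m}\|f\|_{L^2}.
\]
Fix $t$ so large that $2(Ct^2)^m\le e^{\gamma_0t/2}$, and iterate. We obtain $\|\Psi A^\sigma\|_{H^m}\le C_me^{\gamma_0\sigma/2}\|A\|_{C^m}$. Now $\|g_\zeta\|_{H^{-m}}\le C(1+|\zeta|)^{1-m}$. Also, for $|\zeta^c|\ge|\zeta^u|$, the transpose of $1-\Psi$ applied to $g_\zeta$ is rapidly decreasing in $\zeta$. Splitting $A^\sigma=\Psi A^\sigma+(1-\Psi)A^\sigma$ proves~\eqref{eq:high}.

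The bound on $[\cP A^\sigma]_s$, with $\gamma=\gamma_0/4$, follows from~\eqref{eq:low} and from the geometric mean of~\eqref{eq:low} and~\eqref{eq:high}. Finally, $\varrho\av{\psi\cP A^\sigma}$ is the integral of $\psi\cP'A^\sigma$ over the coordinates other than $(Q,h)$, where $\cP'$ is $\cP$ times a smooth density. Its Fourier transform is a restriction of $\widehat{\psi\cP'A^\sigma}$ to frequencies with $\zeta^u=0$. So the second bound follows from the first with a larger $s$.
\end{proof}

Since $r_0$ and $I_2$ are arbitrary, it follows that $K$, $\Sigma$ and $\Gamma$ are smooth. So is
\[
R_{ab}=-\int_0^\infty\av{Y_bF_a^\sigma}\,d\sigma .
\]
If $B$ is centred and $g\in C_c^\infty(I)$, then $\int B\,g(h)\,dz=0$ for all $Q$. Differentiating in $Q_b$ and integrating by parts in $e$ gives $\av{\partial_{Q_b}B}=-\varrho^{-1}\partial_e(\varrho\av{BF_b})$. With $B=F_a^\sigma$ we obtain
\begin{equation}\label{eq:R}
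R=\varrho^{-1}\partial_e(\varrho K)\qquad\text{for }e\in I_1.
\end{equation}

\subsection*{Integration by parts}

Our probability space is the closed manifold $\Omega=\prod_i\Lambda_{Q_0,e_i}$ with the measure $\PP=\prod_i\mu_{Q_0,e_i}$. For a vector field $D$ on $\Omega$, the divergence is defined by $\E[DG]=-\E[G\dv D]$. The state $u(t)=(Q,V,z_1,\dots,z_N)(t)$ is a smooth function on $\Omega$ with values in $\R^{2d+\ell N}$. On this space we use the norm
\[
\|\xi\|=\eps^{-4/3}|\xi^Q|+\eps^{-2/3}|\xi^V|+\sum_i|\xi^i|
\]
and the projections $\Pi^0(u)=\diag(0,0,\pi^0(w_1),\dots,\pi^0(w_N))$.

\begin{prop}\label{prop:D}
Let $\delta>0$. There are constants $\lambda>0$ and $C_m$ such that the following holds for small $\eps$. Let $t\ge0$, $1\le i\le N$ and $v\in\R^\ell$ with $|v|\le1$. Let $\bv$ have component $v$ at the $i$th molecule and all other components zero. Then there is a smooth vector field $D=D_{t,i,v}$ on $\Omega$ such that
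\begin{itemize}
\item[(a)] $\|Du(t)-\Pi^0(u(t))\bv\|\le\delta$;
\item[(b)] $\|D^mu(r)\|\le C_me^{-\lambda(t-r)}$ for $m\ge1$ and $0\le r\le t$;
\item[(c)] $|D^m\dv D|\le C_m$ for $m\ge0$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: derivatives over bounded times.}
Let $\|\cdot\|_*$ be the nuclear norm associated with $\|\cdot\|$. This is the infimum of the sum of the norms over all decompositions into operators of rank one. It satisfies
\[
|\tr M|\le\|M\|_*,\qquad\|M'MM''\|_*\le\|M'\|\,\|M\|_*\,\|M''\|.
\]
The components $M^Q,M^V,M^1,\dots,M^N$ of an operator have bounded rank, so $\|M\|_*$ is at most $C$ times the sum of their operator norms.

Let $\cX$ be the vector field in~\eqref{eq:cut} and $\Phi_r$ its flow. From the weights in the norm and the bound $N\le C\eps^{-1}$,
\[
d\cX=\diag(0,0,\partial_zX(w_1),\dots,\partial_zX(w_N))+O(\eps^{1/3}).
\]
For $m\ge2$ and unit vectors $\xi_1,\dots,\xi_{m-1}$, consider the operator $d^m\cX[\xi_1,\dots,\xi_{m-1},\cdot\,]$. Its $Q$ and $V$ components are bounded. Its $j$th component has norm at most $C(|\xi_1^j|+|\xi_1^Q|+\eps|\xi_1^V|)$, and these numbers have bounded sum. So it has bounded nuclear norm.

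Fix $T_0>0$ and $\kappa\ge3$ such that $d\phi_{T_0}$ expands $E^u$ by at least $3\kappa$ and has norm at most $\kappa/3$ on $E^{cs}$. Over a time $r\le T_0$, each $w_j$ stays within $O(\eps)$ of its frozen orbit. The variational equations then give
\begin{gather}
d\Phi_r=\diag(1,1,\partial_z\phi_r(w_1),\dots,\partial_z\phi_r(w_N))+O(\eps^{1/3}),\label{eq:d1}\\
\|d^m\Phi_r[\xi_1,\dots,\xi_{m-1},\cdot\,]\|_*\le C_m\|\xi_1\|\cdots\|\xi_{m-1}\|,\qquad m\ge2.\label{eq:dm}
\end{gather}
Here~\eqref{eq:dm} follows by induction, because every source term in the equation for $d^m\Phi_r$ is some $d^l\cX$ with $l\ge2$, evaluated on lower derivatives of $\Phi_r$.

Let $\delta'>0$ be small. Choose a smooth field of projections $\pi(w)$, within $\delta'$ of $\pi^0(w)$, whose range is tangent to the shell through $w$. (Approximate $\pi^0$ by smooth matrices with tangent range, and take the spectral projection for the spectrum near $1$.) Define $\Pi(u)$ from $\pi$ as before. The $j$th component of $d^m\Pi[\xi_1,\dots,\xi_{m-1},\cdot\,]\xi$ carries a factor $|\xi^j|$. Hence
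\begin{equation}\label{eq:dPi}
\|d^m\Pi[\xi_1,\dots,\xi_{m-1},\cdot\,]\xi\|_*\le C_m\|\xi_1\|\cdots\|\xi_{m-1}\|\,\|\xi\|,\qquad m\ge1.
\end{equation}

\emph{Step 2: construction of $D$.}
Choose times $0=t_0\le t_1<\dots<t_n=t$, with $n\geq1$, $t_1\le T_0$ and all later gaps equal to $T_0$. Put $u_j=u(t_j)$, and set $u_j=u_0$ for $j<0$ and $u_j=u_n$ for $j>n$. Define
\[
M_j=\begin{cases}d\Phi_{t_{j+1}-t_j}(u_j),&0\le j<n,\\ 2\kappa\,\Pi(u_j),&\text{otherwise.}\end{cases}
\]
On sequences $(\xi_j)_{j\in\mathbb Z}$ with the norm $\sup_j\kappa^{n-j}\|\xi_j\|$, consider the operator
\[
(\cL\xi)_j=\xi_{j+1}-M_j\xi_j .
\]
We compare it with an operator $\cL^0$ that respects the projections $\Pi^0_j=\Pi^0(u_j)$. To define $\cL^0$, replace $M_j$ by
\[
M_j^0=\Pi^0_{j+1}M_j\Pi^0_j+(1-\Pi^0_{j+1})M_j(1-\Pi^0_j)
\]
for $0\le j<n$, and by $M^0_j=2\kappa\Pi^0_j$ otherwise. By~\eqref{eq:d1} and the invariance and uniform continuity of $\pi^0$, we have $\|M_j-M_j^0\|\le C\delta'$ for small $\eps$, with $C$ independent of $\delta'$.

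For $j\ne0$, the operator $M_j^0$ maps the range of $\Pi_j^0$ onto that of $\Pi^0_{j+1}$ and expands it by at least $2\kappa$. On the kernel it has norm at most $\kappa/2$. For $j=0$ the same holds with constants $C^{-1}$ and $C$. Hence $\cL^0\xi=f$ has the unique solution
\[
\xi_j=\sum_{l<j}M^0_{j-1}\cdots M^0_{l+1}(1-\Pi^0_{l+1})f_l-\sum_{l\ge j}(M^0_l\cdots M^0_j)^{-1}\Pi^0_{l+1}f_l ,
\]
where the inverses are taken on the ranges. Thus $\|(\cL^0)^{-1}\|\le C$. For small $\delta'$, a Neumann series shows that $\cG=\cL^{-1}$ exists and lies within $C\delta'$ of $(\cL^0)^{-1}$. It depends smoothly on the point of $\Omega$.

Let $\xi=\cG f$, where $f_n=-2\kappa\Pi(u_n)\bv$ and $f_j=0$ for $j\ne n$. The equations with $j<0$ show that $\xi_j$ lies in the range of $\Pi(u_0)$ and equals $(2\kappa)^j\xi_0$ for $j\le0$. In particular $\xi_0$ is tangent to $\Omega$, and we set $D=\xi_0$. The equations with $0\le j<n$ give
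\begin{equation}\label{eq:Du}
Du_j=\xi_j,\qquad0\le j\le n.
\end{equation}
For $j>n$ we have $\xi_j=(2\kappa)^{j-n-1}\xi_{n+1}$, which forces $\xi_j=0$ because $\xi$ has finite norm. The corresponding solution for $\cL^0$ and $\Pi^0$ has $n$th term $\Pi^0_n\bv$. Thus (a) holds once $\delta'$ is small. We now fix $\delta'$.

\emph{Step 3: higher derivatives.}
Suppose that $\|D^lu_j\|\le C$ for $1\le l\le m$ and all $j$; for $m=0$ there is nothing to assume. By~\eqref{eq:dm} and~\eqref{eq:dPi}, $D^l\cL$ and $D^lf$ are bounded for $l\le m$. So is $D^l\cG$, by repeated use of $D\cG=-\cG(D\cL)\cG$. Hence $D^m\xi$ is bounded in the sequence norm, and~\eqref{eq:Du} gives $\|D^{m+1}u_j\|\le C\kappa^{j-n}$ for $0\le j\le n$. By induction this holds for all $m$. Step~1 extends it to intermediate times, which proves (b) with $\lambda=T_0^{-1}\log\kappa$. We have also shown that the matrix entries of $\cG$ satisfy
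\begin{equation}\label{eq:G}
\|D^m\cG_{lj}\|\le C_m\kappa^{l-j}.
\end{equation}

\emph{Step 4: the divergence.}
Differentiate $\cL\xi=f$ along a tangent vector $\eta$ to $\Omega$. This gives
\[
\partial_\eta\xi_0=\sum_{j\le n}\cG_{0j}\,\cN_j\,\partial_\eta u_j,\qquad
\cN_j=\begin{cases}
2\kappa\,d\Pi(u_0)[\,\cdot\,]\xi_j,&j<0,\\
d^2\Phi_{t_{j+1}-t_j}(u_j)[\xi_j,\cdot\,],&0\le j<n,\\
2\kappa\,d\Pi(u_n)[\,\cdot\,](\xi_n-\bv),&j=n.
\end{cases}
\]
By~\eqref{eq:dm},~\eqref{eq:dPi} and Step~3,
\begin{equation}\label{eq:N}
\|D^m\cN_j\|_*\le C_m\kappa^{j-n}\quad(0\le j\le n),\qquad \|D^m\cN_j\|_*\le C_m(2\kappa)^j\quad(j<0).
\end{equation}

The Riemannian divergence of $D$ is the trace of $\eta\mapsto P_\Omega\partial_\eta\xi_0$ on $T\Omega$, where $P_\Omega$ is the Euclidean orthogonal projection onto $T\Omega$. This projection is block diagonal, so it is bounded together with its derivatives along $D$. For $0\le j\le n$ the factor $\partial_\eta u_j=M_{j-1}\cdots M_0\eta$ may be exponentially large, but it cancels in the trace. Indeed, the $j$th column of $\cG$ solves the homogeneous equations with index less than $j$. Therefore
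\[
P_\Omega\cG_{0j}=\cG_{0j},\qquad M_{j-1}\cdots M_0\,\cG_{0j}=\cG_{jj}.
\]
By cyclicity of the trace,
\[
\dv D=\sum_{j<0}\tr(P_\Omega\cG_{0j}\cN_j)+\sum_{j=0}^n\tr(\cG_{jj}\cN_j)+\sum_{l=1}^ND\log p(w_l(0)),
\]
where $p$ is the smooth positive density of Liouville measure with respect to Riemannian volume on the shells. Apply $D^m$. The first two sums are bounded by geometric series, by~\eqref{eq:G} and~\eqref{eq:N}. The last is bounded by (b). This proves~(c).
\end{proof}

Fix $s=4\dim\cM+9$ and write $[B]=[B]_s$. We fix $\delta$ in the next proof. For a smooth function $G$ on $\Omega$, set
\[
\|G\|_{(t)}=\sup_{i,v}\sum_{m=0}^s\E|D_{t,i,v}^mG| .
\]

\begin{prop}\label{prop:key}
Let $p\le4$ and let $i_1,\dots,i_p$ be distinct. For all $t\ge0$ and all smooth functions $B_1,\dots,B_p$ on $\cM$,
\[
\Bigl|\E\Bigl[G\prod_{k=1}^pB_k(w_{i_k}(t))\Bigr]\Bigr|\le C\|G\|_{(t)}\prod_{k=1}^p[B_k].
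\]
\end{prop}

\begin{proof}
Insert the partition of unity in each factor and apply Fourier inversion. The expectation becomes a bounded number of terms, each a constant multiple of
\begin{equation}\label{eq:fourier}
\int\prod_k\widehat{\psi_kB_k}(\zeta_k)\;\E[\tilde Ge^{\mathrm i\varphi}]\,d\zeta_1\cdots d\zeta_p .
\end{equation}
Here $\varphi=\sum_k\zeta_k\cdot\chi_k(w_{i_k}(t))$ and $\tilde G=G\prod_k\tilde\psi_k(w_{i_k}(t))$, where $\tilde\psi_k$ is a cutoff in the chart $\chi_k$ equal to $1$ on the support of $\psi_k$. By Proposition~\ref{prop:D}(b), $\|\tilde G\|_{(t)}\le C\|G\|_{(t)}$.

Let $|\zeta|=\max_k|\zeta_k|$, attained at the index $k$. We claim that the integrand in~\eqref{eq:fourier} is at most $C(1+|\zeta|)^{2p-s}\|G\|_{(t)}\prod_l[B_l]$. This is integrable by the choice of $s$. If $|\zeta_k^c|\ge|\zeta_k^u|$ or $|\zeta|\le1$, the claim follows from~\eqref{eq:norm}.

Otherwise take $v_l$ as in (C2) for $\zeta_k$, and let $D=D_{t,i_k,v_l}$. By Proposition~\ref{prop:D}(a,b), on the support of $\tilde G$ we have
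\[
|D\varphi|\ge(\tfrac34-C\delta)|\zeta|\ge\tfrac12|\zeta|,\qquad|D^m\varphi|\le C_m|\zeta|,
\]
provided that $\delta$ is small in terms of the charts. Integration by parts replaces $\tilde G$ by $-(D+\dv D)(\tilde G/\mathrm iD\varphi)$. Doing this $s$ times and using Proposition~\ref{prop:D}(c), we get $|\E[\tilde Ge^{\mathrm i\varphi}]|\le C|\zeta|^{-s}\|G\|_{(t)}$. This proves the claim.
\end{proof}

\subsection*{Moment estimates}

Write $\theta(t)=\theta(x(t))$, $\overline A(t)=\eps\sum_iA(w_i(t))$ and $\Delta=(\log\eps)^2$. Thus $\dot V=\overline F-\eps\nabla U$. Note that $e^{-\gamma\Delta}$ is smaller than any power of $\eps$, and that powers of $\Delta$ can be absorbed in $\eps^c$. Differentiating $r\mapsto A^{t-r}(w_i(r))$ gives, for $t'\le t$,
\begin{equation}\label{eq:duh}
A(w_i(t))=A^{t-t'}(w_i(t'))+\eps\int_{t'}^t\theta_b(r)\,(Y_bA^{t-r})(w_i(r))\,dr .
\end{equation}

We call $G$ \emph{slow at time $t'$} if $G=g(x(r_1),\dots,x(r_k))$, where all $r_j\le t'$ and $g$ is bounded together with all its derivatives. Constants may depend on $g$ but not on the $r_j$. By Proposition~\ref{prop:D}(b), such a $G$ satisfies $\|G\|_{(t)}\le C$ for all $t\ge t'$.

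For fixed $A$ and $q$ we have $\|A^\sigma\|_{C^q}\le Ce^{L\sigma}$ for some $L$. We shall combine this crude bound with Proposition~\ref{prop:frozen} by means of the inequality
\begin{equation}\label{eq:min}
\min\{e^{-\gamma\sigma},\eps^{1/2}e^{L\sigma}\}\le\eps^ce^{-\gamma\sigma/2},\qquad\sigma\ge0,
\end{equation}
which holds with $c=\gamma/(4\gamma+4L)$.

\begin{prop}\label{prop:mom}
The following hold for all $t\ge0$.
\begin{itemize}
\item[(a)] There is $q$ such that $\E\,\overline A(t)^2\le C\eps\|A\|_{C^q}^2$ for all centred $A$.
\item[(b)] Let $p\in\{2,4\}$, let $A_1,\dots,A_p$ be components of $F$, and let $\sigma_1,\dots,\sigma_p\ge0$. For $r\le t$ put
\[
S(r)=\eps^p\sum_{i_1,\dots,i_p\ \mathrm{distinct}}\ \prod_{k=1}^pA_k^{\sigma_k+t-r}(w_{i_k}(r)).
\]
If $G$ is slow at time $t'\le t$, then $|\E[G(S(t)-S(t'))]|\le C\eps^{1+c}$, uniformly in the $\sigma_k$.
\item[(c)] $\E|\overline F(t)|^4\le C\eps^{1+c}$.
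\end{itemize}
\end{prop}

\begin{proof}
(a) For $i\ne j$, the function $r\mapsto\E[A^{t-r}(w_i(r))A^{t-r}(w_j(r))]$ vanishes at $r=0$ by assumption~4. Its derivative is obtained by applying $\eps\theta_b(r)Y_b$ to each factor in turn. By Propositions~\ref{prop:frozen} and~\ref{prop:key}, the derivative is at most $C\eps e^{-\gamma(t-r)}\|A\|_{C^q}^2$ in absolute value. Hence $\E\,\overline A(t)^2\le C\eps^2(N+\eps N^2)\|A\|_{C^q}^2$.

(b) In the same way, $\eps^{-1}S'(r)$ is a sum of $p$ terms, each obtained from $S(r)$ by applying $\theta_b(r)Y_b$ to one factor. Let $\sigma=\max_k\sigma_k+t-r$. We bound the expectation of $G$ times such a term in two ways. By Propositions~\ref{prop:frozen} and~\ref{prop:key}, it is $O(e^{-\gamma\sigma})$. Alternatively, sum first over the label of an undifferentiated factor. This produces $\overline{A_k^{\sigma_k+t-r}}(r)+O(\eps)$. Using (a) for this sum and supremum norms for the other factors, we get $O(\eps^{1/2}e^{L\sigma})$ for some $L$. Now apply~\eqref{eq:min} and integrate in $r$.

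(c) Apply (b) with $p=4$, $G=1$, $t'=0$, all $\sigma_k=0$ and all $A_k$ equal to one component $A$ of $F$. Since $\E S(0)=0$, we get $\E S(t)=O(\eps^{1+c})$. Removing the terms with repeated labels by inclusion--exclusion gives
\[
\overline A(t)^4=S(t)+O\bigl(\eps\overline A(t)^2+\eps^2\bigr),
\]
and (a) completes the proof.
\end{proof}

In particular,
\begin{equation}\label{eq:short}
\E|x(t)-x(t')|^2\le C\eps|t-t'|^2,\qquad\E|x(t)-x(t')|^4\le C\eps^{1+c}|t-t'|^4 .
\end{equation}
We can now compute the generator. Write $\partial_a=\partial/\partial V_a$, and define an operator with bounded random coefficients by
\[
\cA_tf=\theta\cdot\nabla_Qf-\nabla U\cdot\nabla_Vf-\overline{R_{ab}}(t)\,\theta_b\,\partial_af+\overline{K_{ab}}(t)\,\partial_a\partial_bf .
\]

\begin{prop}\label{prop:gen}
Let $f$ be bounded together with all its derivatives, and evaluate it at $(x(r_1),\dots,x(r_k),x(t))$. Suppose that $t\ge\Delta$ and all $r_j\le t-\Delta$. Then, with $\cA_t$ acting on the last argument,
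\[
\eps^{-1}\frac d{dt}\E f=\E\,\cA_tf+O(\eps^c).
\]
\end{prop}

\begin{proof}
The left side equals $\E[\theta\cdot\nabla_Qf-\nabla U\cdot\nabla_Vf]+\eps^{-1}\E[\partial_af\,\overline{F_a}(t)]$. Let $t'=t-\Delta$. Let $G_a$ and $G_{ab}$ be $\partial_af$ and $\partial_a\partial_bf$ with $x(t)$ replaced by $x(t')$; they are slow at time $t'$. By Taylor's formula,
\[
\partial_af=G_a+G_{ab}\int_0^\Delta\overline{F_b}(t-\sigma)\,d\sigma+O\bigl(\eps\Delta+|x(t)-x(t')|^2\bigr).
\]
By~\eqref{eq:short}, the remainder has $L^2$ norm $O(\eps^{1/2+c})$, while $\overline F(t)$ has $L^2$ norm $O(\eps^{1/2})$. So $\eps^{-1}\E[\partial_af\,\overline{F_a}(t)]=J_1+J_2+O(\eps^c)$, where
\[
J_1=\eps^{-1}\E[G_a\overline{F_a}(t)],\qquad
J_2=\eps^{-1}\int_0^\Delta\E[G_{ab}\overline{F_b}(t-\sigma)\overline{F_a}(t)]\,d\sigma .
\]

Both terms are evaluated by one replacement. Let $0\le\sigma\le\Delta$, let $B$ be $Y_bF_a^\sigma$ or $F_bF_a^\sigma$, and let $G$ be slow at time $t-\sigma$. We claim that
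\begin{equation}\label{eq:repl}
\E[G\,\overline B(t-\sigma)]=\E[G\,\overline{\av B}(t)]+O(\eps^c).
\end{equation}
Indeed, $\E[G\,\overline{(B-\av B)}(t-\sigma)]$ is $O(e^{-\gamma\sigma})$ by Propositions~\ref{prop:frozen} and~\ref{prop:key}, and $O(\eps^{1/2}e^{L\sigma})$ by Proposition~\ref{prop:mom}(a). So it is $O(\eps^c)$ by~\eqref{eq:min}. Moreover $\av B$ is uniformly Lipschitz in $(Q,e)$, and these variables move with speed $O(\eps)$. This proves~\eqref{eq:repl}.

For $J_1$, apply~\eqref{eq:duh} on $[t',t]$. By Propositions~\ref{prop:frozen} and~\ref{prop:key}, the term at time $t'$ contributes $O(Ne^{-\gamma\Delta})$. Hence
\begin{align*}
J_1&=\int_0^\Delta\E\bigl[G_a\theta_b(t-\sigma)\,\overline{Y_bF_a^\sigma}(t-\sigma)\bigr]\,d\sigma+O(\eps)\\
&=-\E\bigl[\overline{R_{ab}}(t)\,\theta_b(t)\,\partial_af\bigr]+O(\eps^c).
\end{align*}
In the second line we used~\eqref{eq:repl}, moved the slow factors to time $t$ by~\eqref{eq:short}, and extended the integral to infinity by Proposition~\ref{prop:frozen}.

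For $J_2$, fix $\sigma$ and apply~\eqref{eq:duh} to $\overline{F_a}(t)$ on $[t-\sigma,t]$. The integral in~\eqref{eq:duh} contributes
\[
\int_{t-\sigma}^t\E\bigl[G_{ab}\overline{F_b}(t-\sigma)\;\theta(r)\cdot\overline{YF_a^{t-r}}(r)\bigr]\,dr .
\]
For $D=D_{r,i,v}$ and $m\ge1$, Proposition~\ref{prop:D}(b) gives $D^m\overline{F}(t-\sigma)=O(\eps)$. Together with Proposition~\ref{prop:mom}(a), this yields $\|G_{ab}\overline{F_b}(t-\sigma)\theta(r)\|_{(r)}\le C\eps^{1/2}$. So the contribution is $O(\eps^{1/2})$, by Propositions~\ref{prop:frozen} and~\ref{prop:key}. What remains of the integrand of $J_2$ is
\[
\E\bigl[G_{ab}\overline{F_bF_a^\sigma}(t-\sigma)\bigr]
+\eps\sum_{i\ne j}\E\bigl[G_{ab}F_b(w_j(t-\sigma))F_a^\sigma(w_i(t-\sigma))\bigr].
\]
By Proposition~\ref{prop:mom}(b), the second term can be moved back to time $t'$ at a cost $O(\eps^c)$. It then contains the factor $F_a^\Delta$, so it is $O(\eps^{-1}e^{-\gamma\Delta})$ by Propositions~\ref{prop:frozen} and~\ref{prop:key}. To the first term we apply~\eqref{eq:repl}. Integrating in $\sigma$ and arguing as for $J_1$, we obtain $J_2=\E[\overline{K_{ab}}(t)\,\partial_a\partial_bf]+O(\eps^c)$.
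\end{proof}

The last estimate shows that no molecule changes its energy appreciably.

\begin{prop}\label{prop:energy}
For each $T>0$, $\max_i\sup_{t\le T/\eps}|e_i(t)-e_i|\to0$ in probability.
\end{prop}

\begin{proof}
Fix $i$ and let $y(t)=e_i(t)-e_i$. Then $\dot y=\eps\theta_bA_b(w_i)$, where $A_b=Y_bh$ is centred. So
\[
\frac d{dt}\E y^4=4\eps\,\E[y(t)^3\theta_b(t)A_b(w_i(t))].
\]
Let $t'=\max\{t-\Delta,0\}$, so that $|y(t)-y(t')|\le C\eps\Delta$. Replacing $y^3\theta_b$ by its value $G_b$ at time $t'$ changes the expectation by at most
\[
C\,\E\bigl[|y(t)|^3|x(t)-x(t')|+\eps\Delta(|y(t)|+\eps\Delta)^2\bigr]\le C\bigl(\E y(t)^4+\eps^{1+c}\bigr),
\]
by Young's inequality and~\eqref{eq:short}.

If $t'=0$, then $G_b=0$. Otherwise let $r\ge t'$, $D=D_{r,j,v}$ and $m\ge1$. Integrating the equation for $y$ and using Proposition~\ref{prop:D}(b), we get $D^my(t')=O(\eps)$. So $\|G_b\|_{(r)}$ and $\|G_b\theta(r)\|_{(r)}$ are at most $C\,\E(|y(t')|+\eps)^3$. By~\eqref{eq:duh} and Propositions~\ref{prop:frozen} and~\ref{prop:key},
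\[
|\E[G_bA_b(w_i(t))]|\le C\eps\,\E(|y(t')|+\eps)^3\le C\bigl(\E y(t)^4+\eps^2\bigr).
\]
Gronwall's inequality now gives $\E y(t)^4\le C_T\eps^{1+c}$ for $t\le T/\eps$. Summing over $i$, we find that $\max_i|e_i(\tau/\eps)-e_i|\to0$ in probability for each fixed $\tau\le T$. This maximum is uniformly Lipschitz in $\tau$, so the convergence is uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with tightness for the system~\eqref{eq:cut}. The component $Q$ is uniformly Lipschitz in $\tau$. For $V$, let $g(v)=|v|^2/(1+|v|^2)$, and note that the first and second derivatives of $g^2$ are bounded by $Cg$. Fix $t_0$, and put $g_t=g(V(t)-V(t_0))$ and $\tau=\eps(t-t_0)\in[0,T]$. We claim that
\begin{equation}\label{eq:tight}
\E g_t^2\le C\tau^{1+c}.
\end{equation}
For $t-t_0\le\Delta$ this follows from~\eqref{eq:short}, after decreasing $c$. For later times, apply Proposition~\ref{prop:gen} first to $g$ and then to $g^2$. We get
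\[
\E g_t\le C(\tau+\eps\Delta^2),\qquad\E g_t^2\le C\eps^{1+c}+C\tau(\tau+\eps^c).
\]
Since $\tau\ge\eps$ here,~\eqref{eq:tight} follows. Thus $\PP(|V(t)-V(t_0)|\ge\alpha)\le C\alpha^{-4}\tau^{1+c}$ for $0<\alpha\le1$. Kolmogorov's dyadic argument gives tightness of $x^{(\eps)}$ in $C([0,T],\R^{2d})$.

By Proposition~\ref{prop:energy}, assumption~4 and~\eqref{eq:R},
\[
\overline R(t)-\Gamma(Q(t))\to0,\qquad\overline K(t)+\overline K(t)^T-\Sigma(Q(t))\to0
\]
in probability, uniformly for $t\le T/\eps$. Apply Proposition~\ref{prop:gen} to a function of $x(t)$ multiplied by a function of finitely many earlier values of $x$, and integrate in time. It follows that every weak limit of $x^{(\eps)}$ solves the martingale problem for
\begin{equation}\label{eq:cutsde}
dQ=\theta\,d\tau,\qquad dV=-(\nabla U+\Gamma\theta)\,d\tau+\sqrt\Sigma\,dW .
\end{equation}
The matrix $\Sigma$ is smooth, and it is positive semidefinite because $K+K^T$ is a limit of covariance matrices. Hence $\sqrt\Sigma$ is locally Lipschitz and the martingale problem has a unique solution~\cite[Chapters~5 and~6]{SV}. So the slow variables of~\eqref{eq:cut} converge in law to the solution of~\eqref{eq:cutsde}.

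It remains to remove the cutoffs. Equations~\eqref{eq:sde} and~\eqref{eq:cutsde} agree until $|x|$ reaches $r_0$. Let $p(r_0)$ be the probability that this happens by time $T$. The set of paths with $\max_{[0,T]}|x|\ge r_0$ is closed. So, by the convergence just proved and Proposition~\ref{prop:energy}, the solution of~\eqref{eq:cut} solves~\eqref{eq:ode} on $[0,T/\eps]$ with probability at least $1-p(r_0)-o(1)$. Since~\eqref{eq:sde} does not explode, $p(r_0)\to0$ as $r_0\to\infty$. The theorem follows.
\end{proof}

\section{Conclusions}

The introduction to~\cite{MS} distinguishes two sources of stochastic behaviour, a large number of degrees of freedom and a separation of time scales. The model studied here uses both. Chaos makes the force of each molecule decorrelate, and the lag of the molecule behind the moving particle gives that force a bias of order $\eps$. With about $\eps^{-1}$ molecules, the fluctuations add up to the noise and the biases to the friction, on the time scale on which the particle moves. Liouville's theorem relates the two through~\eqref{eq:R}.

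The theorem has clear limits. The molecules interact only through the particle, and the mean force is assumed to vanish. The interactions are smooth, so the billiard problem of~\cite{CD} is not covered. The energies lie in a compact interval, so the Maxwell distribution is reached only by truncation. Unlike~\cite{MS}, we also assume a rate of mixing. Its role includes the bound on collective oscillations of the bath in Proposition~\ref{prop:mom}, an issue that does not arise for a skew product.

Proposition~\ref{prop:D} uses neither mixing nor the Hamiltonian structure of the coupled flow. It may therefore be of use for baths whose molecules also interact weakly with each other. There the energies should follow an exchange process of the type found in~\cite{DL}, and one would like to derive the temperature of the bath from the dynamics. We leave this open.

\begin{thebibliography}{99}
\small
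\bibitem{BT} V. Baladi and M. Tsujii. Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms. \emph{Ann. Inst. Fourier} 57 (2007).
\bibitem{BR} M. V. Berry and J. M. Robbins. Chaotic classical and half-classical adiabatic reactions: geometric magnetism and deterministic friction. \emph{Proc. Roy. Soc. London A} 442 (1993).
\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond. Derivation of an Ornstein--Uhlenbeck process for a massive particle in a rarified gas of particles. \emph{Ann. Henri Poincar\'e} 19 (2018).
\bibitem{CD} N. Chernov and D. Dolgopyat. Brownian Brownian motion I. \emph{Mem. Amer. Math. Soc.} 198 (2009).
\bibitem{CFKMZ} I. Chevyrev, P. K. Friz, A. Korepanov, I. Melbourne and H. Zhang. Multiscale systems, homogenization, and rough paths. In \emph{Probability and Analysis in Interacting Physical Systems}, Springer, 2019.
\bibitem{DSL} J. De Simoi and C. Liverani. Limit theorems for fast-slow partially hyperbolic systems. \emph{Invent. Math.} 213 (2018).
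\bibitem{Dol} D. Dolgopyat. Averaging and invariant measures. \emph{Mosc. Math. J.} 5 (2005).
\bibitem{DL} D. Dolgopyat and C. Liverani. Energy transfer in a fast-slow Hamiltonian system. \emph{Comm. Math. Phys.} 308 (2011).
\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz. A mechanical model of Brownian motion. \emph{Comm. Math. Phys.} 78 (1981).
\bibitem{EGK} M. Engel, M.-A. Gkogkas and C. Kuehn. Homogenization of coupled fast-slow systems via intermediate stochastic regularization. \emph{J. Stat. Phys.} 183 (2021).
\bibitem{FRS} F. Faure, N. Roy and J. Sj\"ostrand. Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances. \emph{Open Math. J.} 1 (2008).
\bibitem{FKM} G. W. Ford, M. Kac and P. Mazur. Statistical mechanics of assemblies of coupled oscillators. \emph{J. Math. Phys.} 6 (1965).
\bibitem{Hol} R. Holley. The motion of a heavy particle in an infinite one dimensional gas of hard spheres. \emph{Z. Wahrsch. Verw. Gebiete} 17 (1971).
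\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.
\bibitem{Jar} C. Jarzynski. Thermalization of a Brownian particle via coupling to low-dimensional chaos. \emph{Phys. Rev. Lett.} 74 (1995).
\bibitem{KL} G. Keller and C. Liverani. Uniqueness of the SRB measure for piecewise expanding weakly coupled map lattices in any dimension. \emph{Comm. Math. Phys.} 262 (2006).
\bibitem{KM} D. Kelly and I. Melbourne. Deterministic homogenization for fast-slow systems with chaotic noise. \emph{J. Funct. Anal.} 272 (2017).
\bibitem{Kir} J. G. Kirkwood. The statistical mechanical theory of transport processes I. \emph{J. Chem. Phys.} 14 (1946).
\bibitem{KSTT} R. Kupferman, A. M. Stuart, J. R. Terry and P. F. Tupper. Long-term behaviour of large mechanical systems with random initial data. \emph{Stoch. Dyn.} 2 (2002).
\bibitem{KuL} S. Kusuoka and S. Liang. A classical mechanical model of Brownian motion with plural particles. \emph{Rev. Math. Phys.} 22 (2010).
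\bibitem{Liv} C. Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159 (2004).
\bibitem{MacKay} R. S. MacKay. Langevin equation for slow degrees of freedom of Hamiltonian systems. In \emph{Nonlinear Dynamics and Chaos: Advances and Perspectives}, Springer, 2010.
\bibitem{Mat} C. Matheus. Some quantitative versions of Ratner's mixing estimates. \emph{Bull. Braz. Math. Soc.} 44 (2013).
\bibitem{MS} I. Melbourne and A. M. Stuart. A note on diffusion limits of chaotic skew-product flows. \emph{Nonlinearity} 24 (2011); corrected version arXiv:1101.3087.
\bibitem{Rat73} M. Ratner. The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature. \emph{Israel J. Math.} 16 (1973).
\bibitem{Rat87} M. Ratner. The rate of mixing for geodesic and horocycle flows. \emph{Ergodic Theory Dynam. Systems} 7 (1987).
\bibitem{RB} J. M. Robbins and M. V. Berry. Discordance between quantum and classical correlation moments for chaotic systems. \emph{J. Phys. A} 25 (1992).
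\bibitem{Rue} D. Ruelle. Differentiation of SRB states. \emph{Comm. Math. Phys.} 187 (1997).
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.
\bibitem{Wil} M. Wilkinson. Dissipation by identical oscillators. \emph{J. Phys. A} 23 (1990).
\end{thebibliography}

\end{document}
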